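\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Jet transcendence and topological algebraizability]{Transcendence in the jet variable and the topological algebraizability problem for analytic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether an analytic map germ can be made algebraic by homeomorphisms of the source and the target. For sets and for functions this is always possible. We define an analogue of the jet transcendence degree of Gregorovi\v{c} and Kossovskiy in this setting, and use it to show that the answer for maps is negative. Our examples are explicit germs $(\K^n,0)\to(\K^p,0)$, for $\K=\R,\C$ and all $n\geq 3$, $p\geq 2$. A variant of the construction gives an analytic function which is not bi-Lipschitz equivalent to a Nash function, answering a question of Parusi\'nski.
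\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\K$ be $\R$ or $\C$. Two map germs $f,g:(\K^n,0)\to(\K^p,0)$ are {\em topologically equivalent} if $g\circ h=\Psi\circ f$ for some germs of homeomorphisms $h$ of $(\K^n,0)$ and $\Psi$ of $(\K^p,0)$. We call an analytic germ {\em topologically algebraizable} if it is topologically equivalent to a Nash germ, that is, to an analytic germ whose components are algebraic functions.

Homeomorphisms enter the subject because analytic coordinate changes are not enough. Whitney \cite{Wh65} found a surface germ in $\C^3$ which no such change makes algebraic. In contrast, Mostowski \cite{Mo84} proved that every analytic set germ is ambiently homeomorphic to an algebraic one. Bilski, Parusi\'nski and Rond \cite{BPR17} extended this to functions:

\smallskip

{\it Every analytic germ $(\K^n,0)\to(\K,0)$ is topologically equivalent to the germ of a polynomial.}

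\smallskip

These theorems have been refined in several directions \cite{BKPR18,Ro18,AP20}; see the surveys \cite{Pa21,PR25}. Less is known for $p\geq2$. Here a homeomorphism of the target is clearly needed, as the germ $x\mapsto(x,e^x-1)$ shows. By Varchenko \cite{Va75}, all map germs outside a set of infinite codimension are topologically equivalent to polynomial ones. On the other hand, Thom \cite{Th62} discovered that polynomial maps have continuous topological moduli, and Nakai \cite{Na84} found such moduli already for germs $(\K^3,0)\to(\K^2,0)$. Their examples are themselves polynomial, so they do not decide the following question. As far as we know, it has remained open.

\smallskip

\noindent{\bf Question.} Is every analytic map germ $(\K^n,0)\to(\K^p,0)$ topologically algebraizable?

\smallskip

We show that the answer is no. Our obstruction is in the spirit of an idea of Gregorovi\v{c} and Kossovskiy \cite{GK24} in CR geometry. They noticed that a biholomorphism, however transcendental, acts birationally on the jet variable of the differential equation associated with a real hypersurface. Hence transcendence in that variable cannot be removed. They measured it by the {\em jet transcendence degree}, and so disproved a conjecture of Huang, Ji and Yau.

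In our setting, the differential equation is replaced by a system of germs of one variable, which records how nearby fibres of a map fold onto the central fibre. Reading dynamical data from the fibres of a map goes back to \cite{Th62,Na84}. We transfer the system to a tangent line and define its jet transcendence degree there (Section 3). This degree vanishes as soon as a merely {\em continuous} change of variable makes the system algebraic (Proposition \ref{obstruct}).

To state the result, call a germ $\phi\in\R\{z\}$ {\em admissible} if it is odd and $\phi'(0)>0$. Its {\em associated system} is
\begin{equation}\label{system}
c_1(z)=z,\quad c_2(z)=2z,\quad c_3(z)=3z,\quad c_4(z)=\phi(z).
\end{equation}
Let $\Pi(\lambda)=(\lambda-1)(\lambda-2)(\lambda-3)(\lambda-4)$. Let $L_1,\dots,L_4$ be the polynomials of degree at most $7$ determined by $L_j(l)=\delta_{jl}$ and $L_j'(l)=0$ for $l=1,\dots,4$. Put
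\[
Q(\lambda,z)=\Pi(\lambda)^2+\sum_{j=1}^4c_j(z)L_j(\lambda),\qquad P(x,y,z)=x^8\,Q(y/x,z).
\]
Then $P$ is a form of degree $8$ in $(x,y)$ with coefficients analytic in $z$, and $P(0,y,z)=y^8$. We use coordinates $(x,y,z,w)\in\K^3\times\K^{n-3}$.

\begin{theorem}[Main Theorem]\label{main}
Let $n\geq3$, $p\geq2$, and let $\phi$ be an admissible germ with positive jet transcendence degree. Then the analytic germ
\[
f_\phi:(\K^n,0)\to(\K^p,0),\qquad f_\phi(x,y,z,w)=\bigl(x,P(x,y,z),0,\dots,0\bigr),
\]
is not topologically equivalent to any Nash germ, and in particular not to any polynomial germ. For $\K=\R$, it is not topologically equivalent to any continuous semialgebraic germ.
\end{theorem}

The hypothesis holds, for instance, for
\begin{equation}\label{example}
\phi(z)=z+(1-z^2)\artanh z,
\end{equation}
and then all Taylor coefficients of $f_\phi$ are rational.

For functions, Parusi\'nski asked whether the homeomorphism in the theorem of \cite{BPR17} can be taken bi-Lipschitz, even if one only requires a Nash model \cite[Open problem 4]{Pa21}. He expected a negative answer, in view of the moduli found in \cite{HP03}. The same form $P$ confirms this.

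\begin{theorem}\label{lip}
Let $n\geq3$, and let $\phi$ be admissible and not algebraic. Then the function germ
\[
f(x,y,z,w)=x^{16}+P(x^2,y,z)
\]
cannot be written as $g\circ h$, where $h$ is a germ of a bi-Lipschitz homeomorphism of $(\K^n,0)$ and $g:(\K^n,0)\to(\K,0)$ is Nash, or just semialgebraic and of class $C^1$.
\end{theorem}

The bound $n\geq3$ in Theorem \ref{lip} is sharp, since a function germ of two variables is a polynomial in suitable analytic coordinates (see \cite{Wh65,Ku86}). We do not know whether it is sharp in the Main Theorem. Sabbah's finiteness theorem \cite{Sa83} for complex maps with two-dimensional source suggests that it may be.

\smallskip

\noindent{\bf Problem.} Is every analytic germ $(\K^2,0)\to(\K^p,0)$ topologically algebraizable?

\section{Preliminaries}

\subsection{Semialgebraic sets}

We use the standard facts of semialgebraic geometry from \cite{BCR98}: the Tarski--Seidenberg theorem, semialgebraic choice, the Nash curve selection lemma and the {\L}ojasiewicz inequality. Every nonempty semialgebraic set $W$ satisfies
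\begin{equation}\label{frontier}
\dim(\overline W\setminus W)<\dim W,
\end{equation}
and the same holds for the complex dimension of a constructible set. The real dimension of a semialgebraic or analytic set equals its topological dimension, so homeomorphisms preserve it.

We also need the following theorem of Kurdyka and Parusi\'nski. For a set $X\subset\R^n\times\R^p$, let $X_t\subset\R^n$ denote its fibre over $t\in\R^p$.

\begin{theorem}[{\cite[Section 1]{KP06}}]\label{KP}
Let $X\subset\R^n\times\R^p$ be semialgebraic. There are a constant $M$ and a partition of $X$ into finitely many semialgebraic sets $X^l$ such that, for all $l$ and $t$, any two points $q,q'\in X^l_t$ are joined in $X^l_t$ by a path of length at most $M|q-q'|$.
\end{theorem}

\subsection{Linearization theorems}

Let $A$ be a holomorphic germ with $A(0)=0$ and $|A'(0)|>1$. By the theorem of Koenigs \cite[\S8]{Mi06}, there is a unique holomorphic germ $\kappa$ with
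\[
\kappa(0)=0,\qquad\kappa'(0)=1,\qquad\kappa\circ A=A'(0)\,\kappa.
\]
It is called the {\em Koenigs coordinate} of $A$. Comparing Taylor coefficients, one sees that every holomorphic germ fixing $0$ and commuting with $A$ is linear in this coordinate.

A real number $\theta$ is {\em Diophantine} if there are $c,C>0$ with $|m\theta-l|\geq c\,m^{-C}$ for all integers $l$ and $m\geq1$. The number $\log3/\log2$ is Diophantine, by the lower bound for linear forms in logarithms \cite[Theorem 3.1]{Ba75}.

\begin{theorem}[Herman \cite{He79}, Yoccoz \cite{Yo84}]\label{HY}
An orientation-preserving real-analytic diffeomorphism of the circle with Diophantine rotation number is real-analytically conjugate to a rotation.
\end{theorem}

A conjugacy to an irrational rotation is unique up to a rotation. Hence every topological conjugacy in Theorem \ref{HY} is analytic. We also recall that the circle has only one real-analytic structure, up to isomorphism.

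\section{The jet transcendence degree of a system of germs}

Let $A$ and $C$ be germs of analytic diffeomorphisms of $(\R,0)$ with $A'(0)>1$. The Koenigs coordinate $\kappa$ of $A$ identifies a neighbourhood of the fixed point canonically with a neighbourhood of zero in the tangent line. It thus turns $C$ into a function $\phi=\kappa\circ C\circ\kappa^{-1}$ of the first-order jet variable. For the pair $A=c_2$, $C=c_4$ from \eqref{system}, this is the given germ $\phi$.

If $A$ and $C$ are both conjugated by an analytic diffeomorphism $h$, then $\kappa$ is replaced by $h'(0)\,\kappa\circ h^{-1}$. So $\phi$ obeys the transformation rule
\begin{equation}\label{rule}
\tilde\phi(z)=c\,\phi(z/c),\qquad c=h'(0).
\end{equation}
As in \cite{GK24}, the rule is algebraic and globally defined in the jet variable, although $h$ is only a germ. The behaviour of $\phi$ far from the origin therefore has an invariant meaning.

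Let $\phi$ be admissible. Call $a>0$ {\em accessible} if $\phi$ extends to a function which is analytic on $[0,a)$, continuous on $[0,a]$ and positive on $(0,a]$. Let $\mathcal K_a$ be the field of germs at $a$ of meromorphic functions of one complex variable. Both $\mathcal K_a$ and $\phi$ lie in the field of left-hand germs at $a$ of meromorphic functions on intervals $(a-\eps,a)$.

\begin{definition}
The {\em jet transcendence degree} of $\phi$, and of its associated system, is the maximum over all accessible $a$ of the transcendence degree of $\mathcal K_a(\phi)$ over $\mathcal K_a$.
\end{definition}

This number is $0$ or $1$, and it is unchanged by \eqref{rule}. For the germ \eqref{example} it equals $1$. Indeed, $a=1$ is accessible and $\mathcal K_1(\phi)=\mathcal K_1(\log(1-z))$. The function $\log(1-z)$ has infinitely many branches around $1$, so it is transcendental over $\mathcal K_1$.

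We now say what it means for the system to become algebraic after a continuous change of variable. Put $T=[0,\infty)$ if $\K=\R$, and $T=\C$ if $\K=\C$.

\begin{definition}
An {\em algebraic model} of the system \eqref{system} is a continuous germ $\zeta:(T,0)\to(\K,0)$ together with a nonzero polynomial $S\in\K[\tau,\tau']$ such that, for all small $\tau,\tau'\in T$ and each $j=1,\dots,4$,
\begin{equation}\label{model}
\zeta(\tau')=c_j(\zeta(\tau))\quad\Longrightarrow\quad S(\tau,\tau')=0.
\end{equation}
\end{definition}

The germs $2z$ and $3z$ force some regularity on any such model.

\begin{lemma}\label{regular}
Let $(\zeta,S)$ be an algebraic model. Then there is a nonconstant real-analytic function $H:(0,\eps)\to\C$ such that, for small $z>0$,
\begin{equation}\label{Hrel}
S\bigl(H(z),H(c_j(z))\bigr)=0,\qquad j=1,\dots,4.
\end{equation}
\end{lemma}

\begin{proof}
Since the $c_j$ are odd, $(-\zeta,S)$ is also an algebraic model. So it suffices to find, for one choice of the sign of $\zeta$, a real-analytic $H:(0,\eps)\to T$ with $H(z)\to0$ as $z\to0$ and $\zeta(H(z))=z$. We begin with two observations.

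\smallskip

(a) {\em The map $\zeta$ is injective near every small $\tau\neq0$.} Write $S=(\tau-\tau')^mS_0$ with $S_0(\tau,\tau)\not\equiv0$. Then $S_0(\tau,\tau)\neq0$ for small $\tau\neq0$, and the claim follows from \eqref{model} with $j=1$.

\smallskip

(b) {\em A germ of a homeomorphism $A$ of $(T,0)$ with $S(\tau,A(\tau))\equiv0$ is $\K$-analytic, with nonzero derivative, at every small $\tau\neq0$.} A factor of $S$ which depends on one variable only vanishes at finitely many points of the graph of $A$. Discard these factors, and also repetitions of factors. By continuity, the remaining polynomial still vanishes on the graph. It has only finitely many common zeros with each of its two partial derivatives, so the implicit function theorem applies.

\smallskip

{\em The case $\K=\R$.} By (a), $\zeta$ is strictly monotone, and we may assume that it increases. Put $H=\zeta^{-1}$, $A=H\circ c_2\circ\zeta$ and $B=H\circ c_3\circ\zeta$. By \eqref{model} and (b), $A$ and $B$ are analytic with positive derivative on some interval $(0,\delta)$, and they commute.

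The quotient of $(0,\delta)$ by $\tau\sim A(\tau)$ is a real-analytic circle, on which $B$ induces an analytic diffeomorphism. The map $\theta\mapsto H(2^\theta)$, defined for large negative $\theta$, induces a homeomorphism of $\R/\Z$ onto this circle. It conjugates the rotation by $\log3/\log2$ to the diffeomorphism induced by $B$. By Theorem \ref{HY} it is analytic. Hence $H$ is analytic for small $z>0$.

\smallskip

{\em The case $\K=\C$.} By (a) and invariance of domain, $\zeta$ is a local homeomorphism on a punctured disc. We claim that $0$ is an isolated zero of $\zeta$. Write $S=(\tau')^mS_1$ with $S_1(\tau,0)\not\equiv0$, and let $\zeta(\tau_0)=0$ for a small $\tau_0\neq0$. For small $\tau'\neq0$, the equation $\zeta(\tau)=\zeta(\tau')$ has a solution $\tau$ which tends to $\tau_0$ as $\tau'\to0$. So \eqref{model} gives $S_1(\tau_0,0)=0$, and this proves the claim.

Take a small open disc $\mathbb D$ about $0$ on whose closure $\zeta$ has no other zero. Let $0<r<\min_{\partial\mathbb D}|\zeta|$ and $\Omega=\mathbb D\cap\{|\zeta|<r\}$. Then $\zeta:\Omega\to\{|z|<r\}$ is proper, so it is a finite covering over the punctured disc. Every component of $\Omega\setminus\{0\}$ accumulates at $0$, so there is only one. Therefore $\zeta=\chi^\nu$ for an integer $\nu\geq1$ and a germ of a homeomorphism $\chi$ of $(\C,0)$. Put
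\[
H(z)=\chi^{-1}(z^{1/\nu}),\qquad A=\chi^{-1}\circ(2^{1/\nu}\chi),\qquad B=\chi^{-1}\circ(3^{1/\nu}\chi).
\]
Then $\zeta(H(z))=z$, $\zeta\circ A=2\zeta$ and $\zeta\circ B=3\zeta$. By \eqref{model}, (b) and Riemann's extension theorem, the commuting germs $A,B$ are holomorphic. The iterates of $A^{-1}$ tend to $0$ uniformly near $0$, so $|A'(0)|>1$.

Let $\kappa$ be the Koenigs coordinate of $A$. The function $\Lambda=\kappa\circ H$ is continuous, has no zeros, and satisfies
\[
\Lambda(2z)=A'(0)\Lambda(z),\qquad\Lambda(3z)=B'(0)\Lambda(z).
\]
The first equation extends $\Lambda$ to $(0,\infty)$, and both equations persist. Thus $\Lambda(sz)\Lambda(1)=\Lambda(s)\Lambda(z)$ for all $s=2^l3^m$ with $l,m\in\Z$, and by density for all $s>0$. It follows that $\Lambda(z)=\Lambda(1)z^\alpha$ for some $\alpha\in\C$. So $H=\kappa^{-1}\circ\Lambda$ is real-analytic for small $z>0$.
\end{proof}

\begin{proposition}\label{obstruct}
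If the system \eqref{system} has an algebraic model, then its jet transcendence degree is zero.
\end{proposition}

\begin{proof}
Let $H:(0,\eps)\to\C$ be as in Lemma \ref{regular}. Let $a$ be accessible, and put $b=\phi(a)>0$. Choose an integer $m\geq 0$ such that $2^m\eps$ exceeds both $a$ and $\max_{[0,a]}\phi$. Then
\[
\eta(z)=H(2^{-m}z)
\]
is analytic and nonconstant on $(0,2^m\eps)$.

Consider the field of right-hand germs at $0$ of meromorphic functions on intervals $(0,\delta)$. For nonconstant elements $u,v$ of this field, write $u\sim v$ if they are algebraically dependent over $\C$. This is an equivalence relation, and it is preserved by the substitutions $z\mapsto z/2$ and $z\mapsto\phi(z)$. By \eqref{Hrel} with $j=2$, we have $\eta\sim H$, and hence $\eta\circ\phi\sim H\circ\phi$. By \eqref{Hrel} with $j=4$, we have $H\sim H\circ\phi$. So there is a nonzero polynomial $\tilde S$ with
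\begin{equation}\label{etarel}
\tilde S\bigl(\eta(z),\eta(\phi(z))\bigr)=0
\end{equation}
for small $z>0$. By the choice of $m$, the left side is analytic on $(0,a)$. Hence \eqref{etarel} holds on all of $(0,a)$.

The germ $\Theta(z,z')=\tilde S(\eta(z),\eta(z'))$ is holomorphic at $(a,b)$. It is nonzero, because the holomorphic extensions of $\eta$ near $a$ and $b$ are open maps. Divide $\Theta$ by the highest possible power of $z-a$ and apply the Weierstrass preparation theorem. We obtain a monic polynomial in $z'$ with coefficients in $\mathcal K_a$. Since $(z,\phi(z))\to(a,b)$ as $z\to a$, equation \eqref{etarel} shows that $\phi$ is a root of it.
\end{proof}

The fields $\mathcal K_a$ cannot be replaced here by $\C(z)$. For example, the germ $\phi(z)=\artanh(\frac12\tanh z)$ is not algebraic, but its system has an algebraic model with $\zeta=\artanh$.

\section{Explicit construction of topological invariants of map germs}

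\subsection{Branching of fibres}

Let $g$ be a representative of a continuous germ $(\K^n,0)\to(\K^p,0)$. A {\em vanishing sequence of fibres} is a sequence $F_k=g^{-1}(t_k)$ with $t_k\neq0$ and $t_k\to0$.

\begin{definition}\label{branch}
Such a sequence {\em branches} at a point $a\in g^{-1}(0)$ if every open neighbourhood $U$ of $a$ has the following property. There are an open set $U'\subset U$, a point $a'\in U'$, and points $q_k,q_k'\in F_k$ tending to $a'$, such that for all large $k$ the points $q_k,q_k'$ are joined by a path in $F_k\cap U$, but by no path in $F_k\cap U'$.
\end{definition}

It is enough to check this for small $U$. Branching passes to subsequences, and it is preserved by topological equivalence. The invariant we use is the set of pairs of points at which one and the same sequence branches.

\subsection{Branching for the germs in the Main Theorem}

The central fibre of $f_\phi$ is $\{x=y=0\}$. The next lemma shows that our invariant contains the graphs of the germs $c_j$.

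\begin{lemma}\label{folds}
Let $a=(0,0,z_a,w_a)$ be close to the origin, let $1\leq j\leq4$, and put $s=c_j(z_a)$. Let $u_k\to0$ and $s_k\to s$ in $\K$, with $u_k\neq0$. Then the fibres
\[
F_k=\{x=u_k,\ P=s_ku_k^8\}=\{(u_k,u_k\lambda,z,w):\ Q(\lambda,z)=s_k\}
\]
of $f_\phi$ branch at $a$.
\end{lemma}

\begin{proof}
By construction $Q(j,z)=c_j(z)$ and $Q_\lambda(j,z)=0$. So
\[
Q(\lambda,z)=c_j(z)+(\lambda-j)^2E(\lambda,z),\qquad E(j,0)=\Pi'(j)^2>0.
\]
The functions $\mu=(\lambda-j)\sqrt E$ and $\omega=c_j(z)$ are $\K$-analytic coordinates near $(\lambda,z)=(j,0)$, in which $Q=\omega+\mu^2$. Fix a chart $\mathcal W=\{|\mu|<r,\ |\omega|<r\}$ with $r<1$. As $a$ is close to the origin, we may assume $|s|<r^2/4$.

Let $U$ be a neighbourhood of $a$ on which $|c_j(z)-s|<r^2/4$. Let $F_k^0$ be the set of points of $F_k\cap U$ with $(\lambda,z)\in\mathcal W$. For large $k$, these points satisfy $|\omega|\leq r^2/2$ and $|\mu|^2=|s_k-\omega|\leq r^2/2$. These inequalities define a compact subset of $\mathcal W$. Hence $F_k^0$ is both open and closed in $F_k\cap U$.

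Fix a small $\delta>0$. For large $k$, the path
\[
\mu\in[-\delta,\delta],\qquad\omega=s_k-\mu^2,\qquad w=w_a
\]
lies in $F_k^0$. Its endpoints $q_k,q_k'$ both tend to $a'=(0,0,c_j^{-1}(s-\delta^2),w_a)$. Put
\[
U'=U\cap\{|c_j(z)-s+\delta^2|<\delta^2/2\}.
\]
For large $k$, we have $|\mu^2-\delta^2|<\delta^2$ on $F_k^0\cap U'$, so $\operatorname{Re}\mu$ has no zero there. But $\mu=-\delta$ at one endpoint and $\mu=\delta$ at the other. So no path in $F_k\cap U'$ joins them.
\end{proof}

\subsection{Algebraicity of branching}

Put $d=n-2$. In this subsection, $g:(\K^n,0)\to(\K^p,0)$ is a germ topologically equivalent to $f_\phi$. We assume that $g$ is Nash if $\K=\C$, and continuous and semialgebraic if $\K=\R$.

The germ $Z=g^{-1}(0)$ is homeomorphic to $(\K^d,0)$, so it has dimension $d$ over $\K$. By Noether normalization, we can fix a linear map $\pi:\K^n\to\K^d$ which is finite-to-one on $Z$ near $0$.

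\begin{proposition}\label{thin}
For a small representative of $g$, there are a nowhere dense subset $N$ of the source and a nonzero polynomial $R$ on $\K^d\times\K^d$ with the following property. If a vanishing sequence of fibres, none of them contained in $N$, branches at points $a$ and $b$ close to $0$, then
\[
R(\pi(a),\pi(b))=0.
\]
\end{proposition}

\begin{proof}
{\em The case $\K=\R$.} We take $N=\emptyset$ and represent $g$ on a small closed ball. By topological invariance of dimension, the image of $g$ has dimension at most $2$, and its fibres have dimension at most $d$. Apply Theorem \ref{KP} to the graph of $g$. This splits each fibre $g^{-1}(t)$ into pieces $X_t^l$. Put
\[
\Delta_t=\bigcup_l\Bigl(\overline{X_t^l}\setminus X_t^l\Bigr)\subset g^{-1}(t).
\]
This is a semialgebraic family, and $\dim\Delta_t\leq d-1$ by \eqref{frontier}.

We claim that if $F_k=g^{-1}(t_k)$ branches at $a$, then $\dist(a,\Delta_{t_k})\to0$. Otherwise, after passing to a subsequence, some open neighbourhood $U$ of $a$ misses all $\Delta_{t_k}$. The finitely many disjoint sets $X^l_{t_k}\cap U$ are then closed in $U$. So a path in $F_k\cap U$ stays in one of them. Take $U',a',q_k,q_k'$ as in Definition \ref{branch}. The points $q_k,q_k'$ lie in the same piece, and so they are joined in $F_k$ by a path of length at most $M|q_k-q_k'|$. For large $k$ this path lies in $U'$, a contradiction.

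Now consider the semialgebraic set
\[
W=\bigcup_{t\neq0}\Delta_t\times\Delta_t\subset\R^n\times\R^n.
\]
Its dimension is at most $2+2(d-1)=2d$. If one sequence branches at $a$ and $b$, then $(a,b)\in\overline W$ by the claim, and $(a,b)\notin W$ because $g(a)=0$. By \eqref{frontier}, the set $(\pi\times\pi)(\overline W\setminus W)\subset\R^{2d}$ has dimension less than $2d$. We take for $R$ a nonzero polynomial vanishing on it.

\smallskip

{\em The case $\K=\C$.} All nonempty fibres of $g$ have pure dimension $d$, so the generic rank of $g$ is $2$. As $g$ is Nash, its image lies in an algebraic surface $Y\subset\C^p$. Choose a linear map $\rho:\C^p\to\C^2$ which is finite on $Y$. Then $\rho\circ g$ has zero set $Z$ near $0$. Hence
\[
G=(\rho\circ g,\pi):(\C^n,0)\to(\C^2\times\C^d,0)
\]
is a finite Nash germ. Fix a proper finite representative $G:\Omega\to\Omega_1\times\Omega_2$, with $\Omega$ bounded and connected.

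The Jacobian $J\not\equiv0$ and the $n$ components of $G$ are algebraic functions of $n$ variables. So they satisfy a nontrivial polynomial relation $\sum_lD_l(G)J^l=0$. After dividing by a power of $J$, we may assume that $D=D_0$ is a nonzero polynomial. Then $D(v,\xi)$, where $(v,\xi)\in\C^2\times\C^d$, vanishes at all critical values of $G$.

We claim that if $F_k=g^{-1}(t_k)$ branches at $a$, and $v_k=\rho(t_k)$, then
\[
\dist\bigl(\pi(a),\{\xi:\ D(v_k,\xi)=0\}\bigr)\to0.
\]
Otherwise, after passing to a subsequence, $D(v_k,\cdot)$ has no zero in a fixed open ball $\mathcal B\subset\Omega_2$ about $\pi(a)$. Then $G^{-1}(\{v_k\}\times\mathcal B)$ is a finite unramified covering of $\mathcal B$. Its components are the images of holomorphic sections $\mathcal B\to\Omega$ of $\pi$. On each component $g$ is constant, because it takes values in the finite set $Y\cap\rho^{-1}(v_k)$.

Apply Definition \ref{branch} to $U=\Omega\cap\pi^{-1}(\mathcal B)$. The points $q_k,q_k'$ lie in one component $\sigma_k(\mathcal B)\subset F_k$. The sections $\sigma_k$ are uniformly bounded, hence uniformly Lipschitz near $\pi(a')$. So $\sigma_k$ maps the segment $[\pi(q_k),\pi(q_k')]$ to a path in $F_k$ from $q_k$ to $q_k'$ whose length tends to $0$. For large $k$ this path lies in $U'$. This contradiction proves the claim.

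Expand $D$ in powers of $\xi$. Let $e(v)$ be a nonzero coefficient multiplied by a nonzero linear form in $v$. Then $e(0)=0$, and $D(v,\cdot)\not\equiv0$ whenever $e(v)\neq0$. The set $N=\{e\circ\rho\circ g=0\}$ is nowhere dense, because $G$ is open. The constructible set
\[
W=\{(v,\xi,\xi'):\ e(v)\neq0,\ D(v,\xi)=D(v,\xi')=0\}
\]
has dimension at most $2+2(d-1)=2d$. If $F_k\not\subset N$, then $e(v_k)\neq0$. So for $a,b$ as in the statement, the claim gives $(0,\pi(a),\pi(b))\in\overline W\setminus W$. By \eqref{frontier}, the slice of $\overline W\setminus W$ at $v=0$ has dimension less than $2d$. We take for $R$ a nonzero polynomial vanishing on it.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $g\circ h=\Psi\circ f_\phi$, with $g$ as in Section 4.3. (A real Nash germ is continuous and semialgebraic.) Let $Z,\pi,N,R$ be as in that section. We construct an algebraic model of the system \eqref{system}.

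\smallskip

{\em Step 1.} Let $a=(0,0,z_a,w_a)$ and $b=(0,0,z_b,w_b)$ be close to $0$, and let $1\leq j\leq4$. We show that
\begin{equation}\label{step1}
z_b=c_j(z_a)\quad\Longrightarrow\quad R\bigl(\pi(h(a)),\pi(h(b))\bigr)=0.
\end{equation}
Put $s=c_j(z_a)=c_1(z_b)$. At the points $(1/k,j/k,z_a,w_a)$ we have $P/x^8=s$. The set $h^{-1}(N)$ is nowhere dense. So we can move these points slightly to get points $m_k\notin h^{-1}(N)$ which tend to $a$, have $x\neq0$, and along which $P/x^8\to s$.

By Lemma \ref{folds}, applied with the indices $j$ and $1$, the fibres of $f_\phi$ through the points $m_k$ branch at both $a$ and $b$. So the fibres of $g$ through the points $h(m_k)$ branch at $h(a)$ and $h(b)$. They are not contained in $N$, and Proposition \ref{thin} gives \eqref{step1}.

\smallskip

{\em Step 2.} We find a continuous germ $\gamma:(T,0)\to(Z,0)$ such that $\pi\circ\gamma$ is polynomial and
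\[
S(\tau,\tau'):=R\bigl(\pi(\gamma(\tau)),\pi(\gamma(\tau'))\bigr)\not\equiv0.
\]
By interpolation, there are polynomial curves $\xi:\K\to\K^d$ which have any prescribed finite jet at $0$ and satisfy
\begin{equation}\label{interp}
R(\xi(1),\xi(2))\neq0.
\end{equation}

Let $\K=\C$, and take such a curve with $\xi(0)=0$. The germ $\pi|_Z$ is finite and surjective. So $\{(\tau,q)\in\C\times Z:\pi(q)=\xi(\tau)\}$ is a germ of an analytic curve, finite over the $\tau$-line. A Puiseux parametrization of one of its branches gives $\gamma$ with $\pi(\gamma(\tau))=\xi(\tau^m)$ for some $m\geq1$. By \eqref{interp}, $S\not\equiv0$.

Let $\K=\R$. Take a small closed ball $K$ about $0$ with $Z\cap K\cap\ker\pi=\{0\}$. The semialgebraic set $\pi(Z\cap K)\subset\R^d$ has dimension $d$ at $0$, so $0$ lies in the closure of its interior $O$. By curve selection, there is a Nash arc $\xi_0$ with $\xi_0(0)=0$ and $\xi_0(\tau)\in O$ for small $\tau>0$. By the {\L}ojasiewicz inequality, $\dist(\xi_0(\tau),\R^d\setminus O)\geq\tau^m$ for some $m$ and all small $\tau>0$.

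Take a polynomial curve $\xi$ which has the same $m$-jet at $0$ as $\xi_0$ and satisfies \eqref{interp}. Then $\xi(\tau)\in O$ for small $\tau>0$. Semialgebraic choice gives a lift $\gamma(\tau)\in Z\cap K$ of $\xi(\tau)$, continuous for small $\tau>0$. By compactness and the choice of $K$, it tends to $0$ as $\tau\to0$. Again $S\not\equiv0$.

\smallskip

{\em Step 3.} Let $\zeta(\tau)$ be the $z$-coordinate of the point $h^{-1}(\gamma(\tau))\in\{x=y=0\}$. By \eqref{step1}, the pair $(\zeta,S)$ is an algebraic model of the system \eqref{system}. By Proposition \ref{obstruct}, the jet transcendence degree of $\phi$ is zero, contrary to the hypothesis.
\end{proof}

\appendix

\section{Bi-Lipschitz equivalence of functions}

Here we prove Theorem \ref{lip}. Henry and Parusi\'nski \cite{HP03} obtained bi-Lipschitz invariants of a function of two variables by comparing its values along mutually tangent polar curves. We let these invariants vary along an axis, as Whitney \cite{Wh65} did with cross-ratios. We also define them in a way which makes their semialgebraicity evident.

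Let $g$ be a $\K$-valued $C^1$ function near a compact set $K\subset\K^n$. Consider sequences of triples $q_k,q_k',q_k''\in K\setminus g^{-1}(0)$, of diameter $\delta_k$, such that
\begin{equation}\label{critical}
\delta_k\,\|dg\|/|g|\to0\quad\text{along each of the sequences } q_k,\ q_k',\ q_k''.
\end{equation}
Let $V(g,K)\subset\K^2$ be the set of all limits of
\[
\bigl(g(q_k')/g(q_k),\ g(q_k'')/g(q_k)\bigr)
\]
along such sequences. If $g$ and $K$ are semialgebraic, then so is $V(g,K)$, by the Tarski--Seidenberg theorem.

\begin{proof}[Proof of Theorem \ref{lip}]
Suppose that $f=g\circ h$, with $g$ semialgebraic of class $C^1$ and $h$ bi-Lipschitz. Since
\[
\|df(q)\|=\limsup_{q'\to q}\frac{|f(q')-f(q)|}{|q'-q|},
\]
the norms $\|df(q)\|$ and $\|dg(h(q))\|$ agree up to a bounded factor. Hence $V(f,K)=V(g,h(K))$. Choose $K$ so that $h(K)$ is a small closed ball about $0$. Then $V=V(f,K)$ is semialgebraic.

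We have $f=x^{16}\hat Q(y/x^2,z)$, where $\hat Q=1+Q$. All critical points of $\hat Q(\cdot,0)=1+\Pi^2$ are real, so its critical values are nonzero. The same then holds for $\hat Q(\cdot,z)$ when $z$ is small.

At the points $(x,jx^2,z,0)$, $j=1,2,4$, we have $f=x^{16}(1+c_j(z))$, $f_y=0$ and $\|df\|=O(|x|^{15})$. This triple has diameter $3|x|^2$, so \eqref{critical} holds as $x\to0$. Therefore
\begin{equation}\label{curve}
\left(\frac{1+2z}{1+z},\ \frac{1+\phi(z)}{1+z}\right)\in V\qquad\text{for all small } z\in\K.
\end{equation}

Next we bound $V$ from above. Take a sequence of triples which defines a point of $V$ other than $(1,1)$. Let $(x_k,y_k,z_k,w_k)$ be any one of its three sequences of points. Put
\[
r_k=\max(|x_k|,|y_k|^{1/2})\in(0,1],\qquad e_k=(x_k/r_k,\ y_k/r_k^2,\ z_k).
\]
After passing to a subsequence, $e_k\to e=(X,Y,z)$ with $(X,Y)\neq(0,0)$. We have $f(rx,r^2y,z)=r^{16}f(x,y,z)$. Euler's identity $xf_x+2yf_y=16f$ and \eqref{critical} thus give $\delta_k=o(r_k)$.

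Suppose that $f_y(e)\neq0$. By homogeneity and \eqref{critical}, we get $\delta_k/r_k^2=o(|f(e_k)|)$. After the same rescaling, the other two points of the triple lie within $\delta_k/r_k^2$ of $e_k$. Since $f$ is Lipschitz near $e$, the ratios of the three values tend to $1$. This case was excluded.

So $f_y(e)=0$. As $f(0,y,z)=y^8$, we get $X\neq0$, and $Y/X^2$ is a critical point of $\hat Q(\cdot,z)$. Thus $f/x^{16}$ tends to a critical value of $\hat Q(\cdot,z)$ along our sequence, and $\delta_k=o(|x_k|)$. The last estimate shows that the limit $z$ is common to the three sequences, and that the ratios of their $x$-coordinates tend to $1$.

Consequently, every point of $V$ other than $(1,1)$ has the form $(v'/v,v''/v)$, where $v,v',v''$ are critical values of one polynomial $\hat Q(\cdot,z)$ with $z\in\K$ small. Away from a discrete set of $z$, the critical values are locally analytic functions of $z$. Hence $\dim_\R V\leq\dim_\R\K$.

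A birational change of coordinates takes the curve \eqref{curve} to the graph of $\phi$. So this graph lies in a semialgebraic set $V'\subset\K^2$ with $\dim_\R V'\leq\dim_\R\K$. If $\K=\C$, intersect $V'$ with $\{\operatorname{Im}z=\beta\}$ for a generic small $\beta$. In both cases, the graph of $\phi$ over a real segment lies in a semialgebraic set of real dimension one. Such a set is a finite union of points and Nash arcs, so a nonzero complex polynomial in the two coordinates vanishes on it. By the identity theorem $\phi$ is algebraic, contrary to the hypothesis.
\end{proof}

\begin{thebibliography}{BKPR18}

\bibitem[AP20]{AP20} J. Adamus, A. Patel, {\it Equisingular algebraic approximation of real and complex analytic germs}, J. Singul. 20 (2020), 289--310.

\bibitem[Ba75]{Ba75} A. Baker, Transcendental Number Theory, Cambridge University Press, 1975.

\bibitem[BKPR18]{BKPR18} M. Bilski, K. Kurdyka, A. Parusi\'nski, G. Rond, {\it Higher order approximation of analytic sets by topologically equivalent algebraic sets}, Math. Z. 288 (2018), 1361--1375.

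\bibitem[BPR17]{BPR17} M. Bilski, A. Parusi\'nski, G. Rond, {\it Local topological algebraicity of analytic function germs}, J. Algebraic Geom. 26 (2017), 177--197.

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste, M.-F. Roy, Real Algebraic Geometry, Springer, 1998.

\bibitem[GK24]{GK24} J. Gregorovi\v{c}, I. Kossovskiy, {\it The jet transcendence degree of a real hypersurface and Huang-Ji-Yau Conjecture}, arXiv preprint, January 2024.

\bibitem[HP03]{HP03} J.-P. Henry, A. Parusi\'nski, {\it Existence of moduli for bi-Lipschitz equivalence of analytic functions}, Compositio Math. 136 (2003), 217--235.

\bibitem[He79]{He79} M. Herman, {\it Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem[Ku86]{Ku86} W. Kucharz, {\it Power series and smooth functions equivalent to a polynomial}, Proc. Amer. Math. Soc. 98 (1986), 527--533.

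\bibitem[KP06]{KP06} K. Kurdyka, A. Parusi\'nski, {\it Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. 43 (2006), 137--177.

\bibitem[Mi06]{Mi06} J. Milnor, Dynamics in One Complex Variable, 3rd ed., Princeton University Press, 2006.

\bibitem[Mo84]{Mo84} T. Mostowski, {\it Topological equivalence between analytic and algebraic sets}, Bull. Polish Acad. Sci. Math. 32 (1984), 393--400.

\bibitem[Na84]{Na84} I. Nakai, {\it On topological types of polynomial mappings}, Topology 23 (1984), 45--66.

\bibitem[Pa21]{Pa21} A. Parusi\'nski, {\it Algebro-geometric equisingularity of Zariski}, in: Handbook of Geometry and Topology of Singularities II, Springer, 2021, 177--222. Numbering as in arXiv:2010.08927.

\bibitem[PR25]{PR25} A. Parusi\'nski, G. Rond, {\it P{\l}oski Approximation Theorem}, arXiv:2505.12356.

\bibitem[Ro18]{Ro18} G. Rond, {\it Local topological algebraicity with algebraic coefficients of analytic sets or functions}, Algebra Number Theory 12 (2018), 1215--1231.

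\bibitem[Sa83]{Sa83} C. Sabbah, {\it Le type topologique \'eclat\'e d'une application analytique}, in: Singularities, Proc. Sympos. Pure Math. 40, Part 2, Amer. Math. Soc., 1983, 433--440.

\bibitem[Th62]{Th62} R. Thom, {\it La stabilit\'e topologique des applications polynomiales}, Enseign. Math. (2) 8 (1962), 24--33.

\bibitem[Va75]{Va75} A. N. Varchenko, {\it Algebro-geometrical equisingularity and local topological classification of smooth mappings}, in: Proc. Internat. Congress of Mathematicians (Vancouver, 1974), Vol. 1, 1975, 427--431.

\bibitem[Wh65]{Wh65} H. Whitney, {\it Local properties of analytic varieties}, in: Differential and Combinatorial Topology, Princeton University Press, 1965, 205--244.

\bibitem[Yo84]{Yo84} J.-C. Yoccoz, {\it Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. (4) 17 (1984), 333--359.

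\end{thebibliography}
\end{document}
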